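\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ex}{\mathbb E}
\newcommand{\E}{\mathcal E}
\newcommand{\EE}{\mathbf E}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\m}{\mathfrak m}
\newcommand{\hB}{\widehat B}
\newcommand{\spt}{\operatorname{spt}}

\title{Regularity of minimizers of the $s$-fractional mass in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We develop an interior regularity theory for integer $k$-currents in $\R^d$ that minimize the $s$-fractional mass, in every codimension $d-k\ge2$. A priori these currents are only flat chains and may have infinite mass.

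For every $s\in(0,1)$, a point with a flat blow-up has multiplicity one, and near it the minimizer is a $C^{1,\gamma}$ submanifold. For $s$ above a dimensional threshold, every minimizer has locally finite mass and is an embedded $C^{1,\gamma}$ submanifold of multiplicity one outside a closed set of dimension less than $k$. For curves the singular set is empty, provided $s$ is close enough to $1$ in terms of an energy bound.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Nonlocal minimal surfaces were introduced by Caffarelli, Roquejoffre and Savin \cite{CRS} as boundaries of sets minimizing the $s$-fractional perimeter. Their basic theorem states that such a boundary is a $C^{1,\gamma}$ hypersurface outside a small closed set; see \cite{SV,CV,CSV} for later refinements.

Cicalese, Heilmann, Kubin, Onoue and Ponsiglione \cite{CHKOP} extended the fractional perimeter to oriented curves in $\R^d$. They asked for a variational theory of their functional on integer currents, and suggested considering currents of any dimension $k$. For an oriented $k$-dimensional surface $T$ the functional is
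\begin{equation}\label{Ms}
M_s(T)=\iint\frac{\vec T(z)\cdot\vec T(z')}{|z-z'|^{k-1+s}}\,d|T|(z)\,d|T|(z').
\end{equation}
For $k=1$ this is the $s$-fractional mass of \cite{CHKOP}, and on boundaries of sets it is a multiple of the fractional perimeter. We prove a counterpart of the theorem of \cite{CRS} in every codimension $d-k\ge2$.

The Plateau problem for $M_s$ has a solution among integral flat chains (Corollary \ref{exist}). Our main result, Theorem \ref{main}, says that for $s\ge s_0(d)$ every local minimizer has locally finite mass and is an embedded $C^{1,\gamma}$ submanifold of multiplicity one, outside a closed set of dimension less than $k$. No bound on the energy or on the density is assumed. The proof rests on an $\e$-regularity theorem which holds for all $s\in(0,1)$ and is uniform as $s\uparrow1$. That theorem also shows, for every $s$, that a point is regular as soon as one of its blow-ups is an integer multiple of a plane (Theorem \ref{flat}). Thus branch points, the central difficulty for area minimizers in higher codimension, do not occur for $M_s$. For $1$-currents we show that there are no singular points at all, if $s$ is close to $1$ in terms of a bound on $(1-s)M_s$ (Theorem \ref{curves}).

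The proof in \cite{CRS} uses a maximum principle and a monotonicity formula, and we know of no analogue of either. Instead we write $M_s$ as the integral of $\ell^2$, where $\ell$ is the intersection number of the current with a random parallelepiped. Since $\ell$ is an integer, $\ell^2\pm\ell\ge0$. This inequality calibrates planes and provides a nonnegative excess, whose decay we prove. The same formula shows that multiplicities larger than one are too expensive to persist over many scales.

Formulas involving squared linking numbers go back to Banchoff and Pohl \cite{BP}; see also O'Hara and Solanes \cite{OS}. Nonlocal calibrations in codimension one are studied by Cabr\'e \cite{Ca}. Our deformation argument adapts that of Federer and Fleming, with intersection numbers as coefficients as in \cite{W,ABO}. The excess decay follows the classical scheme of De Giorgi and Almgren (see \cite{F,SS}). The use of the limit $s\uparrow1$ is due to Caffarelli and Valdinoci \cite{CV}. For curves we borrow Marchal's averaging argument from celestial mechanics \cite{Ma}.

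Other fractional areas in higher codimension have been proposed by Mihaila and Seguin \cite{MS}, who count intersections with discs, and by Serra \cite{Se}. For Serra's functional in codimension two, Caselli, Freguglia and Picenni proved compactness and $\Gamma$-convergence \cite{CFP1,CFP2}, and they asked in \cite{CFP1} whether minimizers are partially regular. To our knowledge, no regularity theorem for the minimizing surfaces was known for any of these functionals in codimension greater than one. Our results concern \eqref{Ms} only.

\medskip
\noindent{\bf Notation of the paper.}
We write $d=k+n$, with $k\ge1$ and $n\ge2$, and $z=(x,y)\in\R^k\times\R^n$. Balls in $\R^d$ and $\R^k$ are denoted by $B_r(z)$ and $B'_r(x)$. We set $\HH=\R^d\times(0,\infty)$ and $\hB_r(z)=B_r(z)\times(0,r)$. We fix $s_*\in(0,1)$, let $s\in[s_*,1)$, and put
\[
\s=1-s,\qquad\kappa=k+\s,\qquad\beta=n+\s,\qquad\alpha=s_*/2,\qquad K(z)=|z|^{\s-k}.
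\]
Unless otherwise indicated, constants depend only on $d$ and $s_*$. \emph{In statements about sequences, $s$ may vary with the index $j$.} Subsequences are not relabeled.

For currents we refer to \cite{F}. We identify them with distributions valued in $k$-vectors, and convergence means convergence of distributions. The mass is $\M(T)$, the mass measure is $|T|$, and $T_{z,r}$ is the image of $T$ under $z'\mapsto(z'-z)/r$. A \emph{cycle} has compact support and no boundary. A \emph{plane} $\pi$ is an oriented affine $k$-plane with multiplicity one. In local statements, planes and graphs are truncated far away. Finally, $\|T\|_b^2=\int|\widehat T|^2|\xi|^{-b}d\xi$. For $0<b<d$, multiplication by a test function is bounded in this norm, and on currents supported in a fixed ball the norm is equivalent to that of $H^{-b/2}$.

\section{The $s$-fractional mass and intersection numbers}
As in \cite{CHKOP}, we extend \eqref{Ms} to compactly supported currents by the Fourier transform, so that $M_s(T)$ is a constant multiple of $\|T\|_\beta^2$.

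\begin{definition}
An \emph{integer chain} is a $k$-current $R+\partial S$, where $R$ and $S$ are integer rectifiable, with finite mass and compact support. An integer chain $T$ with $M_s(T)<\infty$ is \emph{minimizing} in an open set $\Omega$ if $\partial T=0$ in $\Omega$ and $M_s(T)\le M_s(T+\partial S)$ for every such $S$ supported in $\Omega$.
\end{definition}

For $A=(A_1,\dots,A_n)\in(\R^d)^n$, let $D_A$ be the oriented parallelepiped $\{\sum t_iA_i:|t_i|\le\frac12\}$, and let $\chi_A$ be the image of the measure $dt$ on it. For a $k$-vector $\Xi$ we regard $\Xi\wedge A=\Xi\wedge A_1\wedge\dots\wedge A_n$ as a number. Define
\[
\ell_T(\cdot,A)=\chi_A*(T\wedge A).
\]
Up to sign, this is the density of the image of $T\times D_A$ under $(p,q)\mapsto p-q$. The currents $\partial S\times D_A$ and $S\times\partial D_A$ have the same image up to sign, so
\begin{equation}\label{linkmass}
\|\ell_{\partial S}(\cdot,A)\|_{L^1}\le C\,\M(S)\,\M(\partial D_A).
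\end{equation}
For the same reason, if $T$ is an integer chain then $\ell_T(\cdot,A)\in L^1(\R^d;\Z)$. It is the intersection number of $T$ and $z+D_A$.

Let $dA$ be a multiple of the law of $n$ independent vectors with a common smooth radial density, positive exactly on $B_{1/n}$. Then $D_A\subset B_{1/2}$. We normalize by $\int|\vec\pi\wedge A|\,dA=1$ and put $\varsigma_\pi(A)=\operatorname{sgn}(\vec\pi\wedge A)$. On $\HH$ we define $d\m=\s r^{\s-n-1}dz\,dr$. With $\ell=\ell_T(z,rA)$, the \emph{energy}, the \emph{excess} and the \emph{density} are
\[
d\nu_T=\Big(\int\ell^2\,dA\Big)d\m,\qquad dX_{T,\pi}=\Big(\int(\ell^2-\varsigma_\pi\ell)\,dA\Big)d\m,\qquad\Theta_T(z,r)=\frac{\nu_T(\hB_r(z))}{r^\kappa}.
\]
For integers $\ell$ and $\varsigma=\pm1$ we have $2(\varsigma\ell)_-\le\ell^2-\varsigma\ell\le2\ell^2$ and $\ell^2\le2(\ell^2-\varsigma\ell)+1$. Hence, for integer chains,
\begin{equation}\label{Xtri}
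0\le X_{T,\pi}\le2\nu_T,\qquad X_{G+U,\pi}\le C(X_{G,\pi}+\nu_U),\qquad X_{\pi,\pi}=0 .
\end{equation}
Reflections in the directions normal to $\pi$ give $\int\varsigma_\pi(A)\,\Xi\wedge A\,dA=\Xi\cdot\vec\pi$. Therefore, for a test function $\phi(z)$,
\begin{equation}\label{calib}
\int_{\{r<\e\}}\phi\,d(\nu_T-X_{T,\pi})=T(\omega_\pi),\qquad\|\omega_\pi-\e^\s\phi\,\vec\pi\|_{C^m}\le C\s\e^{1+\s}\|\nabla\phi\|_{C^m},
\end{equation}
where $\langle\omega_\pi,\Xi\rangle=\int_0^\e\s r^{\s-1}\int\varsigma_\pi(A)(\phi*\chi_{rA})\,\Xi\wedge A\,dA\,dr$. Rotating $A$ shows that $\omega_\pi$ depends smoothly on $\vec\pi$.

\begin{proposition}[Crofton formula]\label{crofton}
There is $c_s\in[1/C,C]$ such that $\E:=c_s\s M_s$ satisfies $\E(V)=\nu_V(\HH)$ for every cycle $V$. For $\e\ge0$ we have $\nu_V(\{r>\e\})=\E^\e(V)$, where $\E^\e$ is a quadratic form with $0\le\E^\e\le\E$. Its kernel $K^\e$ is scalar and radial, and
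\begin{equation}\label{Keps}
|\nabla^iK^\e(z)|\le C_i\,\s\,w_\e(|z|)\,|z|^{\s-k-i},\qquad w_\e(r):=\min\{1,r/\e\}^\alpha,\quad w_0:=1 .
\end{equation}
The polarized identities also hold for a cycle paired with any smooth compactly supported current.
\end{proposition}

\begin{proof}
Take $\xi=|\xi|e_1$ and expand $\widehat T(\xi)\wedge A$ and $\widehat V(\xi)\wedge A$ in the $n\times n$ minors of $A$. The weight $|\widehat\chi_{rA}(\xi)|^2$ is even in each entry of $A$, so distinct monomials in these minors are orthogonal. If $\partial V=0$, only minors containing the first coordinate occur for $V$. Plancherel's theorem gives
\[
\iint\ell_T(z,rA)\,\ell_V(z,rA)\,dz\,dA=c\,r^{2n}\int(pq^{n-1})(r|\xi|)\,\widehat T\cdot\overline{\widehat V}\,d\xi,
\]
where
\[
p(t)=2t^{-2}\,\Ex[1-\cos(tA_{11})],\qquad q(t)=\int_{-1}^1(1-|\tau|)\,\Ex[A_{12}^2\cos(t\tau A_{11})]\,d\tau .
\]
These are smooth positive symbols of orders $-2$ and $-1$. Integration over $r>\e$ yields the multiplier $\s|\xi|^{-\beta}b(\e|\xi|)$, where $b(t)=c\int_t^\infty\tau^{\beta-1}pq^{n-1}d\tau$. The function $b$ decreases, $1/C\le b(0)\le C$, and $|t^ib^{(i)}(t)|\le C_i(1+t)^{-s}$. Since $\beta+\alpha\le d-\alpha$, a dyadic decomposition in $\xi$ gives \eqref{Keps}.
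\end{proof}

We also need a weak version of the density. With $N=d+5$, set
\[
a_T(z,r)=\sup\{r^{-k}T(\omega):\ \omega\in C_c^\infty(B_r(z)),\ r^i|\nabla^i\omega|\le1\text{ for }i\le N\}.
\]

\begin{lemma}\label{weak}
The following estimates hold, even with $N-1$ in place of $N$.
\begin{itemize}
\item[(a)] $a_T(z,r)\le C\fint_0^r\fint_{B_{2r}(z)}\int|\ell_T(z',tA)|\,dA\,dz'\,dt$.
\item[(b)] For $W\subset\HH$ let $W^*=\bigcup_{(z,r)\in W}\hB_{2r}(z)$. Then $\int_Wa_T^2\,d\m\le C\nu_T(W^*)$. If $T$ is an integer chain, also $\int_Wa_T\,d\m\le C\nu_T(W^*)$.
\item[(c)] If $T$ is an integer chain, then $a_T(z,r)\le C\Theta_T(z,3r)$ and
\[
\fint_{r/2}^r\int_E\int|\ell_T(z,tA)|\,dA\,dz\,dt\le Cr^{n-\s}\nu_T\big((E+B_r)\times(0,r)\big).
\]
The last bound also holds with $(\varsigma_\pi\ell_T)_-$ and $X_{T,\pi}$ in place of $|\ell_T|$ and $\nu_T$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\phi$ be a component of an admissible form, $t\in(r/2,r)$ and $t_i=2^{-i}t$. Then
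\begin{equation}\label{expand}
\phi=\sum_{i\ge0}\chi_{t_iA}*\phi_i,\qquad\phi_0=\phi,\quad\phi_{i+1}=\phi_i-\chi_{t_iA}*\phi_i .
\end{equation}
Each step of the recursion at most doubles the norm, or alternatively gains a factor $t_i$ at the cost of one derivative. Using the second bound in the last $N-1$ steps gives $|\phi_i|\le C2^{-(N-2)i}$. In the same way the series converges in $C^\infty$, and $\spt\phi_i\subset B_{2r}(z)$. Thus
\[
|\langle T\wedge A,\phi\rangle|\le C\sum_i2^{-(N-2)i}\,t_i^{-n}\int_{B_{2r}(z)}|\ell_T(z',t_iA)|\,dz'.
\]
Averaging in $A$ and $t$ proves (a). Part (b) follows from Jensen's inequality, the bound $|\ell|\le\ell^2$ for integers, and Fubini's theorem.

For (c), subdivide $D_{tA}$ into $2^{in}$ translates of $D_{t_iA}$. This gives
\[
t^{-n}\int_E|\ell_T(z,tA)|\,dz\le t_i^{-n}\int_{E+B_r}\ell_T(z,t_iA)^2\,dz .
\]
Multiply by $\s t_i^\s$, integrate against $dA\,dt/t$, and sum, using $\sum_i\s2^{-i\s}\ge1$. The function $(\varsigma\ell)_-$ is subadditive as well, so the same proof applies to it. The bound on $a_T$ now follows from (a).
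\end{proof}

By Ascoli's theorem, integer chains with locally bounded energy therefore have a subsequence $T_j\to T$, and $a_{T_j-T}\to0$ on interior balls.

A matrix kernel $H(z,z')$ is \emph{of type $w_\e$} if its derivatives satisfy \eqref{Keps} with $|z-z'|$ in place of $|z|$. We denote the associated bilinear form by $H(T,V)$.

\begin{lemma}\label{kernel}
If $H$ is of type $w_\e$ and $M_s(T),M_s(V)<\infty$, then $|H(T,V)|\le C\int w_\e(r)\,a_Ta_V\,d\m$. It suffices to integrate over those $(z,r)$ for which $B_r(z)\times B_r(z)$ contains a point $(z',z'')\in\spt H$ with $|z'-z''|>r/10$.
\end{lemma}

\begin{proof}
Multiply $H$ by the partition of unity $1=\iint\psi(|z'-z''|/r)\,\phi((z'-z)/r)\,r^{-d-1}dz\,dr$, with $\spt\psi\subset(\frac1{10},\frac12)$ and $\spt\phi\subset B_{1/2}$. Testing each piece in its two variables proves the estimate for smooth currents. Next, $a_T$ is dominated by a localized and rescaled $H^{-N}$ norm, so that $\int a_T(z,r)^2dz\le Cr^{2n}\int|\widehat T|^2(1+r|\xi|)^{-2N}d\xi$. Hence $\int a_T^2\,d\m\le C\E(T)$, and the form and the estimate extend by density.
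\end{proof}

\begin{lemma}[Localization]\label{local}
Let $\zeta$ be a cutoff between $B_3$ and $B_4$. Then
\[
\E(\zeta T)\le C\int_{B_5\times(0,1)}a_T^2\,d\m+C\s a_T(0,4)^2\le C\nu_T(\hB_8).
\]
If $\partial T=0$ in $B_4$, there is a real cycle $\widetilde T$, supported in $B_3$ and equal to $T$ in $B_2$, with $\|\widetilde T\|_{H^t}\le C_t\|\zeta T\|_{H^t}$ for all $t$. In particular $\nu_T(\hB_1)\le C\E(\zeta T)$.
\end{lemma}

\begin{proof}
For $r\ge1$ we have $a_{\zeta T}(z,r)\le Cr^{-k}a_T(0,4)1_{\{|z|<5r\}}$. The first claim thus follows from Lemmas \ref{kernel} and \ref{weak}, applied first to mollifications. For the second, $Y=d(-\Delta)^{-1}(\zeta T)$ is locally one derivative smoother than $\zeta T$, and $T-\partial Y$ is smooth and closed in $B_3$. Add to $Y$ the primitive of $T-\partial Y$ given by the Poincar\'e lemma. Then multiply by a cutoff between $B_2$ and $B_3$ and take the boundary.
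\end{proof}

\section{Compactness and cutting of integer cycles}
We need to modify a current inside a ball at a cost that is small relative to its energy, uniformly in $s$. Below, $L=L(d)\ge100$ is a large constant. Let $U_j$ be integer chains with $\partial U_j=0$ in $B_L$ and $\nu_{U_j}(\hB_L)\le C\lambda_j$, where $\lambda_j>0$. We call the sequence \emph{negligible} if
\[
\text{either}\quad\lambda_j\to0\qquad\text{or}\qquad a_{U_j}(0,L)+\s a_{U_j}(0,L)^2=o(\lambda_j).
\]

\begin{proposition}\label{fill}
{\rm(a)} Let $U$ be an integer chain with $\partial U=0$ in $B_L$ and $\nu_U(\hB_L)\le\lambda$, and let $0<h\le1$. Then $U=P+\partial S$ in $B_5$, where $P,S$ are integer rectifiable, supported within distance $Ch$ of $\spt U$, and
\[
\M(P)\le Ch^{-\s}\lambda,\qquad\M(S)\le Ch^s\lambda .
\]
{\rm(b)} Let $U_j$ be negligible and let $\zeta$ be a cutoff between $B_4$ and $B_5$. Then $U_j=\partial S_j$ in $B_5$, with $S_j$ integer rectifiable and $\M(S_j)+\s\|\zeta S_j\|_{\beta-1}^2=o(\lambda_j)$.
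\end{proposition}

\begin{proof}
Step 1: {\it Random grids.} Let $h_i=2^{-i}h_0$ with $h_0=h_0(d)$ large, and let $\mathcal G_i$ be the cubical grid with vertices $z_0+h_i\mathsf B\Z^d$. Here $\mathsf B$ is uniformly distributed in a small neighborhood of the identity matrix, and $z_0$ is uniform modulo $h_0\mathsf B\Z^d$. For an $n$-cell $F$, let $c(F)\in\Z$ be the value of $\ell_U$ on $F$, and let $F^*$ be the dual $k$-cell. Put
\[
P_i=\sum c(F)F^*,\qquad n_i=\sum|c(F)|,
\]
summing over the $n$-cells of $\mathcal G_i$ in $B_{Ch_0}$. Almost surely $c$ is additive under subdivision and vanishes on boundaries of $(n+1)$-cells, so $P_i$ is closed near $B_5$. The law of the edge vectors of a cell is dominated by that of $tA$ for $t\in(4nh_i,8nh_i)$. Hence Lemma \ref{weak}(c) gives
\begin{equation}\label{ni}
\Ex\,n_i\le Ch_i^{-\kappa}\lambda .
\end{equation}

In each lattice coordinate, consider the piecewise affine map which sends the midpoints of the two halves of an edge of $\mathcal G_{i-1}$ to the midpoint of that edge. The product of these maps sends $P_i$ to $P_{i-1}$. Deforming one coordinate at a time, we get
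\[
P_i-P_{i-1}=\sum c(F)\,\partial H_F\quad\text{in }B_5 .
\]
The integer polyhedral $(k+1)$-chains $H_F$ are periodic with respect to $\mathcal G_{i-1}$. They are translates of the images under $h_i\mathsf B$ of finitely many model chains $H$.

Define $S_i$ by replacing each of the $|c(F)|$ copies of $\pm H_F$ by the cone over its boundary. The vertices of the cones are independent, and uniform in $B_1$ in the coordinates of the model. Then $P_i-P_{i-1}=\partial S_i$ in $B_5$ and $\M(S_i)\le Ch_i^{k+1}n_i$. By \eqref{ni}, $\Ex\M(S_i)\le Ch_i^s\lambda$, so $P_i$ converges in $B_5$, almost surely and in mean. For fixed $\mathsf B$, the limit is invariant under a dense group of translations of $z_0$, so it equals its mean. The mean of $P_i$ is a mollification of $U$ at scale $h_i$. The limit is therefore $U$, and
\begin{equation}\label{deform}
U=P_i+\partial\sum_{i'>i}S_{i'}\quad\text{in }B_5 .
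\end{equation}
Markov's inequality proves (a).

Apply (a) with $h=|v|\le1$, sweep $P$ along the vector $v$, and use \eqref{linkmass}. For $D_A\subset B_1$ we obtain
\begin{equation}\label{equi}
\int_{B_2}|\ell_U(z+v,A)-\ell_U(z,A)|\,dz\le C|v|^s\lambda .
\end{equation}
After enlarging $L$, a rescaled version of \eqref{equi} covers all the cells used above.

Step 2: {\it The quadratic norm of $S_i$.} Write $h=h_i$. Since $\|\cdot\|_{\beta-1}^2$ has the kernel $c|z|^{\s-k-1}$, a single cone has squared norm at most $Ch^{\kappa+1}/\s$. Given the grid, the cones are independent. Hence the conditional variance of $S_i$ in this norm is at most $Ch^{\kappa+1}n_i/\s$.

In $B_5$ the conditional mean of $S_i$ equals $\bar S_i=\sum\tilde c(F)\bar H_F$. Here $\bar H_F$ is the mean cone, the sum is over all $n$-cells, and $\tilde c$ comes from a real cycle $\widetilde U$ which agrees with $U$ in a large ball (Lemma \ref{local}). We claim that
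\begin{equation}\label{mean}
\Ex\|\bar S_i\|_{\beta-1}^2\le Ch\int|\widehat{\widetilde U}|^2|\xi|^{-\beta}\min\{h|\xi|,(h|\xi|)^{-s}\}\,d\xi .
\end{equation}

The mean cone of a model satisfies $|\bar H|\le C(|z|^{1-d}\phi)*|\partial H|$ for a cutoff $\phi$. This convolution gains one derivative, and $\|\,|\partial H|\,\|_{n+1/2}<\infty$. So $\|\bar H\|_{\beta-1}\le C$, with no factor $1/\s$. Let $\Gamma$ be the lattice dual to $2\Z^d$. As $\bar H$ has compact support, its Fourier transform is reproduced by convolution with a Schwartz function. Consequently
\[
g(\xi'):=\sum_{q\in\Gamma}|\widehat{\bar H}(\xi'+q)|^2|\xi'+q|^{1-\beta}\le C\operatorname{dist}(\xi',\Gamma)^{1-\beta}.
\]
Consider one periodic family of cells, spanned by the columns $h\mathsf B_I$. By Parseval's identity in $z_0$, the mean squared norm of its contribution is at most
\[
Ch^{1+\beta-2n}\int|\widehat{\ell_{\widetilde U}}(\xi,h\mathsf B_I)|^2\,g(\xi')\,d\xi,\qquad\xi'=h\mathsf B^T\xi .
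\]
In lattice coordinates, $\partial\widetilde U=0$ bounds the component of $\widehat{\widetilde U}$ complementary to $I$ by $C|\widehat{\widetilde U}||\xi_I'|/|\xi'|$. Thus
\[
|\widehat{\ell_{\widetilde U}}|^2\le Ch^{2n}|\widehat{\widetilde U}|^2f(\xi'),\qquad f(\xi')=\frac{|\xi'_I|^2}{|\xi'|^2}\prod_{l\in I}\frac1{1+(\xi_l')^2}.
\]
Let $R=h|\xi|$. As $\mathsf B$ varies, $\xi'$ has density at most $CR^{-d}$ on $\{R/2\le|\xi'|\le2R\}$. For $R\le1$ this gives $\Ex[fg]\le CR^{1-\beta}$. For $R\ge1$, summation over unit cubes gives $\Ex[fg]\le CR^{-d}R^{k-1}=CR^{-n-1}$. This proves \eqref{mean}.

Step 3: {\it Proof of (b).} For fixed $i$ we have $n_i/\lambda_j\to0$ in probability. If $\lambda_j\to0$, this holds because $n_i$ is an integer with mean tending to zero. In the other case, mollification at scale $\delta$ and \eqref{equi} give $\Ex n_i\le C_i\delta^s\lambda_j+C_{i,\delta}\,a_{U_j}(0,L)$ for every $\delta$.

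Next, $\s$ times the right side of \eqref{mean} is at most $Ch_i\lambda_j$, and it is $o(\lambda_j)$ for fixed $i$. Indeed, high frequencies carry a small factor. On bounded frequencies $\s|\widehat{\widetilde U_j}|^2\le C\s a_{U_j}(0,L/3)^2=o(\lambda_j)$; when $\lambda_j\to0$ this uses Lemma \ref{weak}(c).

So every term of the series $\sum_i\M(S_i)/\lambda_j$ and $\sum_i(\s/\lambda_j)^{1/2}\|\zeta S_i\|_{\beta-1}$ tends to zero in probability. The means of the terms are at most $Ch_i^s$ and $Ch_i^{1/2}$, so both sums tend to zero in probability. If $h_0$ is large, then with probability at least $1/2$ the dual $k$-cells of $\mathcal G_0$ miss $B_5$. We conclude by \eqref{deform} with $i=0$.
\end{proof}

\begin{corollary}\label{exist}
Let $T_0$ be an integer chain with $M_s(T_0)<\infty$, and let $E$ be compact. Then $M_s$ attains its minimum among integer chains $T$ with $\partial T=\partial T_0$ and $\spt(T-T_0)\subset E$. Every solution is minimizing in $\operatorname{int}E\setminus\spt\partial T_0$.
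\end{corollary}

\begin{proof}
Scale so that $E\subset B_1$, and take a minimizing sequence. By Proposition \ref{fill}(a) and the Federer--Fleming compactness theorem, the cycles $T_j-T_0$ are totally bounded in the integral flat norm. A limit is an integer chain, and $M_s$ is weakly lower semicontinuous.
\end{proof}

From now on $\vartheta=1/(2d+2)$, and $\e>0$ is small.

\begin{proposition}[Cutting]\label{cut}
Let $U_j$ be negligible, let $\mu_j$ be measures on $\R^d$ of mass at most $C\lambda_j$, and fix $\e$. There are $z_j\in B_{1/4}$ and integer rectifiable currents $S_j$, supported in $\overline{B_1(z_j)}$, such that $V_j=\partial S_j$ equals $U_j$ in $B_1(z_j)$ and
\[
\E(V_j)\le C\lambda_j,\qquad\M(S_j)+\E^\e(V_j)=o(\lambda_j),\qquad\nu_{V_j}(\mathcal A_j\times(0,\e))+\mu_j(\mathcal A_j)\le(C\e^\vartheta+o(1))\lambda_j .
\]
Here $\mathcal A_j$ is the $\sqrt\e$-neighborhood of $\partial B_1(z_j)$.
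\end{proposition}

\begin{proof}
Let $Y$ be the filling of Proposition \ref{fill}(b), multiplied by a cutoff between $B_2$ and $B_3$. Then $\s\|Y\|_{\beta-1}^2=o(\lambda_j)$, and $\E(\partial Y)\le C\lambda_j$ by Lemma \ref{local}. Let $g$ be the indicator function of $B_1$ or of $B_1\setminus B_{1-2\sqrt\e}$, and put $\delta=1$ or $\delta=\e^\vartheta$ accordingly. We have $|\widehat g(\xi')|^2\le C(1+|\xi'|)^{-d-1}$. Interpolating with $|\widehat g|\le\|g\|_{L^1}$ gives also $|\widehat g(\xi')|^2\le C\delta(1+|\xi'|)^{-d-1/2}$. With $g_z=g(\cdot-z)$, Plancherel's theorem in $z$ yields
\[
\int|\widehat{\partial(g_zY)}(\xi)|^2dz\le C\int|\widehat g(\xi')|^2\big(|\widehat{\partial Y}(\xi-\xi')|^2+|\xi'|^2|\widehat Y(\xi-\xi')|^2\big)d\xi' .
\]
We integrate against $\s|\xi|^{-\beta}$ and use $|\xi|^{1-d}*|\xi|^{-\beta}=c|\xi|^{1-\beta}$. Together with the same computation for $g_zY$, this gives
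\[
\int\E(\partial(g_zY))\,dz\le(C\delta+o(1))\lambda_j,\qquad\s\int\|g_zY\|_{\beta-1}^2\,dz=o(\lambda_j).
\]
Also, the mean over $z\in B_{1/4}$ of the $\mu_j$-measure of the neighborhood of $\partial B_1(z)$ is at most $C\sqrt\e\lambda_j$.

Choose $z_j$ by Markov's inequality and set $S_j=Y\llcorner B_1(z_j)$. On $\mathcal A_j\times(0,\e)$, the intersection numbers of $V_j$ are those of $\partial(g_{z_j}Y)$ for the second choice of $g$. This proves the last estimate. Finally $\s\|V_j\|_{\beta+1}^2\le C\s\|S_j\|_{\beta-1}^2=o(\lambda_j)$, so $\E^\e(V_j)\le C_\e\s\|V_j\|_{\beta+s}^2=o(\lambda_j)$ by H\"older's inequality.
\end{proof}

\section{Density estimates and asymptotic behavior of minimizers as $s\uparrow1$}
Multiplicities are unbounded, so the influence of distant parts of a minimizer is not controlled a priori. The next lemma derives such a control from minimality.

\begin{lemma}\label{universal}
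If $T$ is minimizing in $B_2$ and $\E(T)\le\Lambda$, then
\[
\s a_T(z,r)\le C_0+C\sqrt\Lambda\min\{r,1\}\qquad\text{for all }z\in B_{3/2},\ r>0 .
\]
\end{lemma}

\begin{proof}
By duality,
\begin{equation}\label{dual}
\s a_T(z,r)^2\le Cr^{-\kappa}\E(T),
\end{equation}
so we may assume $r<1/10$. Let $\omega$ be admissible for $a_T(z,r)$. Put $\phi=(-\Delta)^{-1}\omega$ and $Y=c(-\Delta)^{\beta/2}d\phi$, with $c$ chosen so that $\E(T,\partial Y)=\s T(d^*d\phi)$. With a cutoff $\zeta$ between $B_{7/4}$ and $B_{15/8}$,
\[
\s T(\omega)=\E(T,\partial(\zeta Y))+\E\big(T,\partial((1-\zeta)Y)\big)+\s T\big(d((1-\zeta)d^*\phi)\big).
\]
By the decay of the Riesz kernels, the last two terms are at most $C\sqrt\Lambda r^d$. By scaling, $\|\nabla^i(\zeta Y)\|_{L^1}\le Cr^{k+s-i}$ for $i\le3$.

For a $(k+1)$-cube $Q\subset B_2$ of side $t$, comparison with $T\pm\partial Q$ gives
\[
|\E(T,\partial Q)|\le\tfrac12\E(\partial Q)\le Ct^{-s}\M(Q).
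\]
Expand each component of $\zeta Y$ as in \eqref{expand}, using coordinate $(k+1)$-cubes of side $c2^{-i}r$ with the corresponding orientation. The $i$-th coefficient has $L^1$ norm at most $C4^{-i}r^{k+s}$. Summing over $i$, we get $|\E(T,\partial(\zeta Y))|\le Cr^k$.
\end{proof}

We say that $T$ is \emph{tame} in $\Omega$ if it is minimizing in $\Omega$ and $\s a_T(z,r)\le C_0(1+r^{\alpha/2})$ for all $z\in\Omega$ and $r>0$. Tameness is preserved by the rescalings $T_{z,r}$ with $r\le1$. By Lemma \ref{universal}, \emph{every minimizer becomes tame, on any relatively compact subset of its domain, after a sufficiently large dilation}. The factor depends only on $\E(T)$ and on the distance to the boundary.

Let $T$ be minimizing in $B_4$ and let $T'$ be a competitor with $\spt(T'-T)\subset B_2$. Proposition \ref{crofton}, applied after mollifying $T+T'$, gives
\begin{equation}\label{compare}
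\nu_T(B_3\times(0,\e))\le\nu_{T'}(B_3\times(0,\e))+\E^\e(T+T',T'-T).
\end{equation}
The same holds with the excess in place of $\nu$, because $\int\ell_{T'-T}(z,A)\,dz=0$.

\begin{lemma}\label{comparison}
Let $T_j$ be tame in $B_L$, and let $G_j$ be integer chains without boundary in $B_L$. Assume that $(\nu_{T_j}+\nu_{G_j})(\hB_L)\le C\lambda_j$ and that $T_j-G_j$ is negligible. For each $\e$ there are $z_j\in B_{1/4}$ with
\[
\nu_{T_j}(B_1(z_j)\times(0,\e))\le\nu_{G_j}(B_{1-\sqrt\e}(z_j)\times(0,\e))+(C\e^\vartheta+o(1))\lambda_j .
\]
The same holds for the excess. Moreover $\nu_{T_j-G_j}(\hB_{1/2}\cap\{r>\e\})=o(\lambda_j)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{cut}, with $\mu_j$ the spatial marginal of $\nu_{T_j}\llcorner\hB_L$, and use \eqref{compare} with $T'=T_j-V_j$. This current equals $G_j$ in $B_1(z_j)$ and $T_j$ outside the closed ball. On $\mathcal A_j\times(0,\e)$ we use $\nu_{T'}\le2\nu_{T_j}+2\nu_{V_j}$.

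It remains to show that $\E^\e(T_j,V_j)=o(\lambda_j)$. With $\zeta$ as in Lemma \ref{local}, $\E^\e(\zeta T_j,V_j)=o(\lambda_j)$ by the Cauchy--Schwarz inequality. By \eqref{Keps} and tameness, on $B_2$ we have
\begin{equation}\label{far}
|d(K^\e*((1-\zeta)T_j))|\le C\sum_{i\ge0}2^{-is}\s a_{T_j}(0,2^i)\le C .
\end{equation}
So the remaining part is at most $C\M(S_j)=o(\lambda_j)$. The last assertion holds because $\ell_{T_j-G_j}=\ell_{V_j}$ on $\hB_{1/2}$.
\end{proof}

\begin{corollary}[Density estimates]\label{density}
Let $T$ be tame in $B_r(z)$, with $r\le L$.
\begin{itemize}
\item[(a)] For every $\eta>0$, $\ \Theta_T(z,r/2L)\le\eta\,\Theta_T(z,r)+C(\eta)\,a_T(z,r)$.
\item[(b)] If $z\in\spt T$, then $\Theta_T(z,r)\ge c_0>0$.
\item[(c)] If tame currents $T_j$ with locally bounded energy converge in an open set, every limit point there of the sets $\spt T_j$ lies in the support of the limit.
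\end{itemize}
\end{corollary}

\begin{proof}
Rescale to $B_L$, and use Lemma \ref{comparison} with $G_j=0$ and $\lambda_j=\Theta_{T_j}(0,L)$. Letting $\e\to0$ gives $\Theta_{T_j}(0,\frac12)=o(\lambda_j)$ for negligible sequences. By tameness $\s a_T(0,L)^2\le Ca_T(0,L)$. Arguing by contradiction, for each $\eta$ we find $\delta>0$ such that $\Theta_T(z,r/2L)\le\eta\Theta_T(z,r)$ whenever $a_T(z,r)\le\delta\Theta_T(z,r)$ or $\Theta_T(z,r)\le\delta$.

The first case gives (a). If $\Theta_T(z,r)$ is small, we iterate the second case with $\eta=(2L)^{-d}$ at every $z'\in B_{r/2}(z)$. By Lemma \ref{weak}(c), $a_T(z',t)\le C(t/r)^d$ for small $t$. A partition of unity at scale $t\to0$ shows that $T=0$ near $z$, which proves (b). Part (c) follows from (a) and (b).
\end{proof}

\begin{proposition}\label{limit}
Let $s_j\to1$, and let $T_j$ be tame in $B_{2L}$ with $\Theta_{T_j}(0,2L)$ bounded. A subsequence converges in $B_{2L}$ to a locally integer rectifiable current $T$, and the following hold.
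\begin{itemize}
\item[(a)] Given $0\le\phi\in C_c^\infty(B_{1/2})$ and $\delta>0$, there are finitely many planes $\pi_i$ and test functions $\phi_i\ge0$ with $\sum\phi_i=\phi$, such that
\[
\limsup_j\sum_i\int_{\{r<\e_j\}}\phi_i\,dX_{T_j,\pi_i}\le\delta\qquad\text{whenever }\e_j\to0 .
\]
\item[(b)] If $\sup_{R\ge1}\s R^{-\alpha}a_{T_j}(0,R)\to0$, then $T$ minimizes the mass in $B_{1/2}$.
\end{itemize}
\end{proposition}

\begin{proof}
The limit is integer rectifiable by the closure theorem and Proposition \ref{fill}(a), applied in small balls with $h=\s$. Take a weak limit of $\nu_{T_j}$ on $B_{2L}\times[0,1)$, and call $\nu_0$ its restriction to $\{r=0\}$. By \eqref{calib} and the positivity of the excess, $\nu_0\ge(\vec T\cdot\vec\pi)|T|$ for every $\pi$. Hence $\nu_0\ge|T|$. This lower bound does not use minimality.

Every integral cycle $G$ is a limit of polyhedral cycles $P$ with $\M(P)\to\M(G)$; see \cite[4.2.21]{F}. We may assume that $P$ has multiplicity one, by replacing each copy of a face with the cone over its boundary from a generic point near its barycenter. Then $r^{-n}\iint\ell_P^2\,dz\,dA=\M(P)+O(r)$ and $\E^1(P)=O(\s)$, so $\E(P)\to\M(P)$. A diagonal argument gives cycles $G_j\to G$ with $\E(G_j)\to\M(G)$. By the lower bound, $\nu_{G_j}\to|G|\otimes\delta_0$ and $\E^\e(G_j)\to0$.

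Choose $G$ equal to $T$ in $B_{3L/2}$, by slicing and coning. Lemma \ref{comparison} with $\lambda_j=1$ gives $\nu_0(B)\le|T|(B)+C\e^\vartheta$ for some ball $B\supset B_{3/4}$. Thus $\nu_0=|T|$ on $B_{3/4}$. By \eqref{calib}, the upper limit in (a) is at most $\sum_i\int\phi_i(1-\vec T\cdot\vec\pi_i)\,d|T|$, which can be made small by Lusin's theorem.

For (b), let $Z$ be an integral cycle in $B_{1/2}$. Take approximations as above, $Z_j\to Z$ supported in $B_{1/2}$ and $G_j\to G+Z$. Repeat the proof of Lemma \ref{comparison}, cutting $T_j+Z_j-G_j$ and using the competitor $T_j+Z_j-V_j$. The additional terms in \eqref{compare} tend to zero, since $\E^\e(Z_j)\to0$ and the sum in \eqref{far} now tends to zero. Hence $|T|(B)\le|T+Z|(B)+C\e^\vartheta$, and we let $\e\to0$.
\end{proof}

\section{Approximation by graphs}
In this section $\pi=\R^k\times\{0\}$ and $X_T=X_{T,\pi}$. For $u:\R^k\to\R^n$ we denote the graph by $G_u$, write $\delta u=u(x)-u(x')$, and set
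\[
[u]_E^2=\s\iint_{E\times E}\frac{|\delta u|^2}{|x-x'|^{k+1+s}}\,dx\,dx' .
\]
We use two results of \cite{BBM1,BBM2}, both uniform in $s\in[s_*,1)$. First, $\int_{B'_r}|u-\fint_{B'_r} u|^2\le Cr^{1+s}[u]^2_{B'_r}$. Second, sequences with $[u_j]_{B'_r}+\|u_j\|_{L^2(B'_r)}$ bounded are precompact in $L^2(B'_r)$.

Let $u$ be Lipschitz. Split $G_u=G^0+G^+$, where $G^0$ is the component along $\vec\pi$. Horizontal planes have no other component. Comparing $G_u$ with the plane at height $c$ by the vertical homotopy, we get $a_{G^+}(z,r)\le Cr^{-k-1}\int_{B'_r(x)}|u-c|$. Hence
\begin{equation}\label{Gplus}
a_{G^+}(z,r)^2\le Cr^{-2k-2}\,1_{\{|y-u(x)|\le Cr\}}\iint_{B'_r(x)\times B'_r(x)}|\delta u|^2 .
\end{equation}

\begin{lemma}\label{graph}
{\rm(a)} Let $|\nabla u|\le C$. Then $X_{G_u}(B'_r\times\R^n\times(0,r))\le C[u]^2_{B'_{3r}}$. If $u$ has compact support and $\e\ge0$, then
\[
X_{G_u}(\{r>\e\})\le C\s\iint w_\e(|x-x'|)\frac{|\delta u|^2}{|x-x'|^{k+1+s}}\,dx\,dx' .
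\]
{\rm(b)} If $u$ is smooth and $|\nabla u|\le1$, then $[u]^2_{B'_r}\le CX_{G_u}(B'_{2r}\times\R^n\times(0,r))$.
\end{lemma}

\begin{proof}
(a) Let $u$ have compact support and put $W=G_u-\pi$. Then $\ell_W$ is integrable, $\int\ell_W\,dz=0$, and $|\ell_\pi|\le1$. Apply Proposition \ref{crofton} to $W$ and to mollified truncations of $\pi$, and pass to the limit:
\begin{equation}\label{Xgraph}
\begin{split}
X_{G_u}(\{r>\e\})&=2\E^\e(\pi,W)+\E^\e(W)\\
&=\iint\big(K^\e(x-x',\delta u)-K^\e(x-x',0)\big)dx\,dx'+\E^\e(G^+).
\end{split}
\end{equation}
Since $K^\e$ is radial, $\nabla_yK^\e$ vanishes at $y=0$, and \eqref{Keps} bounds the integral. Lemma \ref{kernel} and \eqref{Gplus} bound the last term. For the local estimate, apply this to a cutoff of $u-\fint_{B'_{3r}}u$ and use the Poincar\'e inequality.

(b) Consider first parallelepipeds of scale $1$. Let $e=e_{k+1}$, and fix $A_i$ close to $e_{k+i}/2n$ for $i\ge2$. Each point can be written uniquely as $z=p-be-\sum_{i\ge2}\theta_iA_i$ with $p=(x,u(x))$, and $(x,b,\theta)$ are bi-Lipschitz coordinates. Let $l$ be the linear form vanishing on $\pi,A_2,\dots,A_n$ with $l(e)=1$, so that $b=l(p-z)$.

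Suppose that the points $z^\pm=z\pm A_1/2$ are close to each other and to $G_u$. The intersections of $G_u$ with $z+D_A$ then correspond to the zeros of $b$ on $[z^-,z^+]$. Up to a common sign,
\[
\ell_{G_u}(z,A)=1_{\{b^->0\}}-1_{\{b^+>0\}},\qquad\varsigma_\pi(A)=\operatorname{sgn}l(z^+-z^-).
\]
So $\varsigma_\pi\ell=-1$ if $b^->0>b^+$ and $b^--b^+<l(p^--p^+)$. This set of pairs $(b^-,b^+)$ has area $\frac12l(p^--p^+)_+^2$. As $A_2,\dots,A_n$ vary, $l$ covers an open subset of $\{l\in(\R^n)^*:l(e)=1\}$. Integrating, symmetrizing and rescaling, we get for $t<r$
\[
t^{-n}\int_{B'_{2r}\times\R^n}\int(\ell^2-\varsigma_\pi\ell)(z,tA)\,dA\,dz\ge c\,t^{-k-2}\int_{B'_r}\int_{|x-x'|<ct}|\delta u|^2 .
\]
Integration against $\s t^{\s-1}dt$ bounds the part of $[u]_{B'_r}^2$ with $|x-x'|<cr/2$. The rest is bounded by subdividing segments.
\end{proof}

\begin{lemma}\label{zero}
Let $T_j$ be tame in $B_R$, with $\nu_{T_j}(\hB_R)$ bounded and $X_{T_j}(\hB_R)\to0$. A subsequence converges in $B_R$ to a locally finite sum $T=\sum q_i\pi_i$ of distinct translates of $\pi$, with positive integers $q_i$. For small $A$, $\ell_{T_j}(\cdot,A)\to\ell_T(\cdot,A)$ in $L^1$ on interior balls.
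\end{lemma}

\begin{proof}
The $L^1$ convergence follows from \eqref{equi}, so $\ell_T$ is integer valued. By Lemma \ref{weak}(c), $\varsigma_\pi(A)\ell_T(\cdot,tA)\ge0$. Letting $t\to0$ gives $\varsigma_\pi(A)\,T\wedge A\ge0$. If $\vec\pi\wedge A=0$, we can approximate $A$ with either sign of $\varsigma_\pi$, and so $T\wedge A=0$. Hence $T$ is $\vec\pi$ times a nonnegative measure. Since $\partial T=0$, this measure has the form $dx\otimes\mu(dy)$. Almost every small parallelepiped in $\R^n$ has integer $\mu$-measure, so $\mu$ is a locally finite sum of unit Dirac masses.
\end{proof}

\begin{proposition}[Lipschitz approximation]\label{lip}
Let $T_j$ be tame in $B_{L^3}$, with $X_{T_j}(\hB_{L^3})+a_{T_j-\pi}(0,L^3)^2\le E_j$ and $0<E_j\to0$. Then $\spt T_j\cap B_{L^3/4}\subset\{|y|\le o(1)\}$. For large $j$ there are smooth maps $u_j$ with $|\nabla u_j|\le1$, $\|u_j\|_\infty\to0$ and
\[
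\nu_{T_j-G_{u_j}}(\hB_{4L})+[u_j]^2_{B'_L}+\|u_j\|^2_{L^2(B'_L)}\le CE_j .
\]
\end{proposition}

\begin{proof}
We drop the index $j$. By \eqref{calib} the energy is bounded on $\hB_{L^3/2}$, so Corollary \ref{density}(c) gives the assertion on the support. We work in the cylinder $B'_{2L^2}\times\{|y|<L^2\}$. By the constancy theorem, $T$ projects there to a constant multiple of $\pi$. The constant is an intersection number and tends to $1$, so it equals $1$.

If $\phi=\phi(x)$, the form $\omega_\pi$ in \eqref{calib} is a function of $x$ times $dx$, by reflection in $y$. So $T(\omega_\pi)=\pi(\omega_\pi)$. The images of $\nu_T$ and $X_T$ under $(x,y,r)\mapsto(x,r)$ therefore satisfy
\begin{equation}\label{proj}
\bar\nu=\bar X+\s r^{\s-1}dx\,dr\qquad(r\le1).
\end{equation}
Call a pair $(x,r)\in B'_{L^2}\times(0,1]$ \emph{bad} if $\bar X(B'_r(x)\times(0,r))>\delta_0r^\kappa$.

Step 1: {\it One sheet in good cylinders.} Given $\eta>0$, we can choose $\delta_0$ with the following property. If $8r\le1$ and $(x,8r)$ is not bad, any two points of $\spt T$ over $B'_r(x)$ have heights differing by at most $\eta r$.

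Otherwise take counterexamples with $\delta_0\to0$, rescaled to $r=1$. By \eqref{proj}, Lemma \ref{zero} applies in the balls of radius $6$ around the two points. By Corollary \ref{density}(c), each limit contains a horizontal plane through its center. Let $0\le\phi\in C_c^\infty(B'_1(x))$ be nonzero, and let $\psi_1(y),\psi_2(y)$ be disjointly supported cutoffs around the two heights. For a small fixed $\e$, \eqref{calib} and $X_T\ge0$ give $\int_{\{r<\e\}}\phi\psi_i\,d\nu_T\ge\e^\s\int\phi-o(1)$ for $i=1,2$. By \eqref{proj}, the sum of these integrals is at most $\e^\s\int\phi+o(1)$, a contradiction.

Step 2: {\it Construction of $u$.} Fix a small $\eta$ and the corresponding $\delta_0$, and put
\[
\rho(x)=\max\Big\{E^{1/\s},\ \sup_{(x',r)\text{ bad}}\big(r-\tfrac1{100}|x-x'|\big)\Big\}.
\]
This function is positive and $\frac1{100}$-Lipschitz, and it tends to zero uniformly. No pair $(x,r)$ with $r>\rho(x)$ is bad. Vitali's lemma gives disjoint bad discs $B'_{r_i}(x_i)$ with $\rho^\s\le E+C\sum r_i^\s1_{B'_{Cr_i}(x_i)}$. Thus
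\begin{equation}\label{rho}
\int_{B'_{L^2}}\rho^\s\le CE+C\sum r_i^\kappa\le CE .
\end{equation}
By Step 1 and the bound on the support, any two points of $\spt T$ over $B'_{L^2}$ satisfy $|y-y'|\le2\eta(|x-x'|+\rho(x))$. Every $x$ has such a point above it. Gluing these heights with a partition of unity at scale $\rho$ produces a smooth $u$ with
\[
|\nabla^iu|\le C_i\eta\rho^{1-i}\quad(i\ge1),\qquad|y-u(x)|\le C\eta\rho(x)\quad\text{on }\spt T .
\]
For small $\eta$ we have $|\nabla u|\le1$.

Step 3: {\it The energy of $U=T-G_u$.} By Lemma \ref{weak}(b), \eqref{proj} and \eqref{rho},
\[
\int_{\{r\le\rho(x)\}}a_T^2\,d\m\le C\bar\nu(\{r\le3\rho(x)\})\le CE .
\]
The same bound holds for $G_u$, since $a_{G_u}\le C1_{\{|y-u(x)|\le2r\}}$.

Now let $\rho(x)<r\le16L$, and let $\omega$ be admissible for $a_U(z,r)$. The map $(x,y)\mapsto(x,u(x))$ sends $T$ to $G_u$. The homotopy formula for $(x,u(x)+t(y-u(x)))$ gives $U(\omega)=T(\Psi)$. Here $\Psi$ is supported over $B'_r(x)$ and satisfies $|\nabla^i\Psi|\le Cr^{-1}\rho^{1-i}$ on $\{|y-u|\le C\rho\}$, for $i\le N-1$. By \eqref{proj} and Lemma \ref{weak}(c), $a_T\le C$ at scales comparable to $\rho$. A partition of unity at that scale yields
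\[
a_U(z,r)\le Cr^{-k-1}\,1_{\{|y-u(x)|\le Cr\}}\int_{B'_{4r}(x)}\rho\ \le C .
\]
The integral of $a_U^2\,d\m$ over this region is at most $C\s\int\rho\int_{\rho/2}^\infty r^{\s-2}dr\,dx\le CE$. Also $a_U(0,16L)\le CE$. Lemma \ref{local} now gives $\nu_U(\hB_{4L})\le CE$.

The bound on $[u]_{B'_L}$ follows from \eqref{Xtri} and Lemma \ref{graph}(b). Finally, for a test map $\phi:B'_4\to\R^n$ and a cutoff $\psi(y)$,
\begin{equation}\label{height}
\int u\cdot\phi=(T-\pi)\big(\psi(y)\,y\cdot\phi(x)\,dx\big)+O(E)=O(\sqrt E).
\end{equation}
Together with the Poincar\'e inequality, this bounds the $L^2$ norm.
\end{proof}

\section{Regularity at flat points}
For a plane $\pi$ we define the total excess
\[
\EE(z,r,\pi)=r^{-\kappa}X_{T,\pi}(\hB_r(z))+a_{T-\pi}(z,r)^2+\sup_{R\ge1}\big(\s R^{-\alpha}a_{T-\pi}(z,Rr)\big)^2 .
\]
Passing to a smaller ball of comparable size increases it by at most a constant factor.

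\begin{proposition}[Excess decay]\label{decay}
There is $\e_0>0$ with the following property. If $T$ is tame in $B_1$, $0\in\spt T$ and $\EE(0,1,\pi)\le E$ with $0<E\le\e_0$, then there are $\theta\in[\e_0,\frac12]$ and a plane $\pi'$ with
\[
\EE(0,\theta,\pi')\le E/2,\qquad|\vec\pi'-\vec\pi|\le\sqrt E/\e_0 .
\]
\end{proposition}

\begin{proof}
Take counterexamples with $\e_0=1/j$. We drop the index $j$, and constants may now depend on the sequence. By \eqref{calib} and Corollary \ref{density}(c), the distance from the base point to $\pi$ tends to zero. After a rigid motion and a fixed dilation, $\pi=\R^k\times\{0\}$, the base point $\bar z$ tends to $0$, and $\EE(0,8L^3,\pi)\le CE$.

Let $u$ be given by Proposition \ref{lip}, and put $G=G_u$ and $U=T-G$. We may assume that $s_j\to s_\infty\le1$ and that $u/\sqrt E\to v$ in $L^2(B'_L)$. We record two estimates.

First, let $H$ be a kernel of type $1$ supported in $B_{10}\times B_{10}\cap\{|z-z'|\le1\}$. By Lemma \ref{kernel}, both parts of Lemma \ref{weak}(b), the bound $a_G\le C$, and \eqref{Gplus},
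\begin{equation}\label{near}
|H(T,T)-H(G,G)|+|H(G^+,G^+)|\le CE .
\end{equation}
Second, let $H$ be a radial scalar kernel of type $1$ vanishing near the origin. Put $F=d(H*T)$, and define $F_\pi$ by the corresponding convergent integral of $\nabla H$ over $\pi$. By symmetry $F_\pi=0$ on $\pi$. A dyadic sum as in \eqref{far} gives
\begin{equation}\label{force}
\|F-F_\pi\|_{C^m(B_{10})}\le C_{m,H}\sqrt E,\qquad|F_\pi|\le C_H|y| .
\end{equation}

Step 1: {\it The limit is of class $C^{1,\alpha}$.} Let $\varphi\in C_c^\infty(B'_4;\R^n)$ and $Z=(0,\psi(y)\varphi(x))$, where $\psi$ is a cutoff between $\{|y|\le1\}$ and $\{|y|<2\}$. The images of $T$ under $\mathrm{id}+\tau Z$ are competitors. Split $K=K_0+K_1$ radially, with $K_0=K$ on $B_{1/2}$ and $\spt K_0\subset B_1$. Both parts of the energy are smooth in $\tau$, the first by Lemma \ref{kernel} and the second because $K_1$ is smooth. Their derivatives at $\tau=0$ add up to zero.

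The derivative for the kernel $\s K_1$ is $2T(Z\lrcorner F)$. By \eqref{force},
\[
T(Z\lrcorner F)=\pi(Z\lrcorner(F-F_\pi))+G(Z\lrcorner F_\pi)+O(E),
\]
which is bounded by $C\int(\sqrt E+|u|)|\varphi|+O(E)$. Only the error $O(E)$ depends on higher norms of $\varphi$.

The derivative for $\s K_0$ has the form $H(T,T)$ with $H$ as in \eqref{near}. Up to $O(E)$, only the terms of $H(G,G)$ involving $G^0$ remain. They are
\[
\s\iint\nabla_yK_0(x-x',\delta u)\cdot\delta\varphi+2\s\iint K_0(x-x',\delta u)\,\nabla\varphi(x):\nabla u(x') .
\]
Since $|\nabla u|\le1$, linearizing in $u$ costs $O([u]^2_{B'_5})=O(E)$. After an integration by parts the result is $\s\iint J(x-x')\,\delta u\cdot\delta\varphi$, where $J(x)=(\partial^2_{y_1}K_0+\Delta_xK_0)(x,0)$. For $|x|<\frac12$,
\[
J(x)=\big((\s-k)+(\s-k)(\s-2)\big)|x|^{\s-k-2}=s(k-\s)\,|x|^{-k-1-s}.
\]
The normalizing constant of $(-\Delta)^{(1+s)/2}$ is comparable to $\s$, and $J$ differs from the above power by a bounded integrable function. We divide by $\sqrt E$ and pass to the limit. With a cutoff $\zeta$ between $B'_6$ and $B'_7$,
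\[
|(-\Delta)^{(1+s_\infty)/2}(\zeta v)|\le C(1+|v|)\quad\text{in }B'_4 .
\]
Finitely many applications of interior $L^p$ regularity and the Sobolev embedding give $v\in H^{1+s_\infty,p}_{\rm loc}(B'_4)$ for all $p<\infty$. Hence $v\in C^{1,\alpha}(B'_3)$.

Step 2: {\it Tilting the plane.} Let $\pi'$ be the graph of $\sqrt E\,l$, where $l(x)=v(0)+\nabla v(0)x$, and let $\pi''$ be the graph of $-\sqrt E\,l$. In \eqref{calib} we have $\omega_{\pi'}+\omega_{\pi''}-2\omega_\pi=O(E)$ in $C^N$. Since $X_{T,\pi''}\ge0$, it follows that $X_{T,\pi'}(\hB_{2L^3})\le CE$. Thus $\EE(0,2L^3,\pi')\le CE$.

Move $\pi'$ to $\R^k\times\{0\}$ by a rigid motion within $O(\sqrt E)$ of the identity, and apply Proposition \ref{lip} again. By \eqref{height}, the new limit is $v-l$ in $B'_4$. We may therefore assume that $v(0)=0$ and $\nabla v(0)=0$. To reach a contradiction, it is enough to prove, for small fixed $\theta$ and with $C$ independent of $\theta$, that
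\begin{equation}\label{goal}
\EE(\bar z,\theta,\pi)\le(C\theta^{2\alpha}+o(1))E .
\end{equation}
For $\theta\le r\le1$, the vertical homotopy gives
\[
a_{T-\pi}(\bar z,r)\le C_\theta E+Cr^{-k-1}\int_{B'_{2r}}|u|\le(Cr^\alpha+o(1))\sqrt E .
\]
For $r\ge1$ we have $\s a_{T-\pi}(\bar z,r)\le Cr^\alpha\sqrt E$. This bounds the last two terms of $\EE$ as required.

For the first term we dilate by $1/(4\theta)$ and keep the notation. Now $\|v\|_{C^1(B'_6)}\le C\theta^\alpha$, while the other estimates hold with constants $C_\theta$. We must show that $X_T(\hB_{1/2})\le(C\theta^{2\alpha}+o(1))E$.

Step 3: {\it A competitor.} Fix $\e$ and apply Proposition \ref{cut} to $U$, with $\lambda=C_\theta E\to0$. For $\mu$ take the spatial marginal of $\nu_U\llcorner\hB_3$, plus the marginal on $\pi$ of the integrand of $[u]^2_{B'_4}$. We obtain a unit ball $B$ and a cycle $V=\partial S$.

Let $D=B\cap\pi$. Take a cutoff $\phi$ in $D$ that vanishes within distance $\e$ of $\partial D$ and equals $1$ beyond distance $2\e$. Set
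\[
\tilde u=u+\phi(\sqrt Ev-u),\qquad T'=G_{\tilde u}+U-V .
\]
Then $T'$ is a competitor, and $|\nabla\tilde u|\le2$ for large $j$.

Consider scales $r<\e$. For centers outside a $C\e$-neighborhood of $\partial B$, the intersection numbers of $T'$ are those of $T$ outside $B$, and those of $G_{\sqrt Ev}$ inside $B$. By Lemma \ref{graph}(a), the inner part has excess at most $C\theta^{2\alpha}E$. In the neighborhood we use $X_{T'}\le C(X_{G_{\tilde u}}+\nu_U+\nu_V)$. A covering by discs of radius $\e$ and Lemma \ref{graph}(a) bound the first term by $C[\tilde u]^2_{D'}$, where $D'$ is a $C\e$-neighborhood of $\partial D$. Moreover
\[
[\tilde u]^2_{D'}\le C[u]_{D'}^2+CE[v]_{D'}^2+C_\e\|u-\sqrt Ev\|_{L^2(B'_4)}^2\le(C_\theta\e^\vartheta+o(1))E .
\]
Hence the excess version of \eqref{compare} gives
\begin{equation}\label{small}
X_T(B_{1/2}\times(0,\e))\le(C\theta^{2\alpha}+C_\theta\e^\vartheta+o(1))E+\E^\e(T+T',T'-T).
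\end{equation}

Step 4: {\it The last term in \eqref{small} is $o(E)$.} Split $K^\e=K'+K''$ with a radial cutoff at scale $\tau\ll\e$, so that $\spt K'\subset B_\tau$. Let $H=\phi_0(x)\psi(y)K'(z-z')$, where the cutoff equals $1$ on $B_3$. The contribution of $K'$ is $H(T',T')-H(T,T)$, and $(\e/\tau)^\alpha H$ is of type $1$. By \eqref{near} and the Taylor expansion used after \eqref{Xgraph},
\[
|H(T,T)-H(\pi,\pi)|\le C_\theta(\tau/\e)^\alpha E .
\]
The same holds for $T'$, because $U-V$ is an integer chain with local energy $O(E)$ and $[\tilde u]^2_{B'_L}\le C_\theta E$ for large $j$.

Next, $T'-T=\partial(S'-S)$, where $S'$ is the vertical homotopy from $G$ to $G_{\tilde u}$. Estimate \eqref{force} holds for $T'$ as well. So the contribution of $K''$ is at most
\[
C_{\tau,\theta}\int|\tilde u-u|\,(\sqrt E+|u|+|\tilde u|)+C_{\tau,\theta}\M(S)=o(E).
\]
We let $j\to\infty$ and then $\tau\to0$.

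Step 5: {\it Scales larger than $\e$.} Let $\zeta$ be a cutoff between $B'_1$ and $B'_2$. By \eqref{Xtri},
\[
X_T(\hB_{1/2}\cap\{r>\e\})\le CX_{G_{\zeta u}}(\{r>\e\})+C\E^\e(V).
\]
The last term is $o(E)$. We bound the first by Lemma \ref{graph}(a), writing $\zeta u=\sqrt E\zeta v+g$. The first summand contributes at most $C\theta^{2\alpha}E$. The second contributes at most $C_\theta(\tau/\e)^\alpha E+C_\tau\|g\|_{L^2}^2$ for every $\tau$, hence $o(E)$. Adding \eqref{small} and letting $\e\to0$ proves \eqref{goal}.
\end{proof}

Define $\gamma>0$ by $\e_0^{2\gamma}=1/2$. A point $z\in\spt T$ is \emph{regular at scale $r$} if $T_{z,r}$ agrees in $B_1$ with the graph, over some plane and with multiplicity one, of a map $u$ with $|\nabla u|\le1$ and $[\nabla u]_{C^{0,\gamma}}\le1$. It is \emph{regular} if it is regular at some scale, and \emph{singular} otherwise.

\begin{theorem}[$\e$-regularity]\label{epsreg}
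There is $\e_1=\e_1(d,s_*)>0$ such that, if $T$ is tame in $B_1$, $0\in\spt T$ and $\EE(0,1,\pi)\le\e_1$, then $0$ is regular at scale $1/100$.
\end{theorem}

\begin{proof}
Iterate Proposition \ref{decay} at each $z\in\spt T\cap B_{1/2}$. For $r\le\frac12$ we obtain planes $\pi_{z,r}$ with
\[
\EE(z,r,\pi_{z,r})\le C\e_1r^{2\gamma},\qquad|\vec\pi_{z,r}-\vec\pi|\le C\sqrt{\e_1}.
\]
By \eqref{calib} and Corollary \ref{density}(c), the set $\spt T\cap B_{r/4}(z)$ lies within distance $\eta r$ of $\pi_{z,r}$, where $\eta\to0$ as $\e_1\to0$. Hence $\spt T\cap B_{1/16}$ is contained in the graph over $\pi$ of a map $u$ with small Lipschitz constant. Flatten this graph by a bi-Lipschitz map. The constancy theorem for flat chains \cite[4.1.31]{F} shows that $T$ is an integer multiple of it in $B_{1/20}$. The multiple is $1$ because $a_{T-\pi}$ is small.

Let $M_{z,r}$ be the slope of $\pi_{z,r}$. Testing with forms containing exactly one $dy_i$ gives
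\[
\Big|r^{-k}\int(\nabla u(x')-M_{z,r})\,\phi\Big(\frac{x'-x}r\Big)dx'\Big|\le C\sqrt{\e_1}\,r^\gamma\|\phi\|_{C^N}\qquad\text{for }\phi\in C_c^\infty(B'_{1/2}).
\]
So the mollification of $\nabla u$ at scale $r$ has derivatives in $x$ and in $r$ bounded by $C\sqrt{\e_1}r^{\gamma-1}$. This implies $[\nabla u]_{C^{0,\gamma}}\le C\sqrt{\e_1}$ on $B'_{1/50}$.
\end{proof}

\begin{corollary}\label{weakreg}
Let $T_j$ be tame in $B_{R_j}$, with $R_j\to\infty$, locally bounded energy and $0\in\spt T_j$. If $T_j$ converges to a plane $\pi$, then $0$ is a regular point of $T_j$ for large $j$.
\end{corollary}

\begin{proof}
Lemma \ref{comparison} with $G_j=\pi$, together with \eqref{Xtri}, gives $X_{T_j,\pi}(\hB_{1/2})\to0$. We have $a_{T_j-\pi}(0,R)\to0$ for each $R$, and $\s R^{-\alpha}a_{T_j-\pi}(0,R)\le CR^{-\alpha/2}$ by tameness. So $\EE(0,\frac12,\pi)\to0$.
\end{proof}

\begin{theorem}[Flat points are regular]\label{flat}
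Let $s\in(0,1)$, let $T$ be minimizing in $\Omega$, and let $z\in\spt T\cap\Omega$. Suppose that $T_{z,r_j}\to q\pi$ for some $r_j\to0$, some plane $\pi$ and some $q\in\Z$. Then $|q|=1$ and $z$ is regular. In particular, wherever $T$ has locally finite mass in $\Omega$, $|T|$-almost every point is regular.
\end{theorem}

\begin{proof}
Take $s_*=s$. By Lemma \ref{universal}, $a_T(z,r)$ is bounded. Iterating Corollary \ref{density}(a) shows that $\Theta_T(z,r)$ is bounded as $r\to0$. By Corollary \ref{density}(c), $q\ne0$, and we may assume $q\ge1$.

Let $W=G_{t\varphi}-\pi$, where $\varphi\ne0$ is a test map and $t>0$ is small. Minimality gives $2\E(T_{z,r_j},W)+\E(W)\ge0$. We can pass to the limit, using Lemma \ref{local} on bounded sets and the sum in \eqref{far} outside them. With \eqref{Xgraph} we obtain
\[
0\le2q\,\E(\pi,W)+\E(W)=q\,X_{G_{t\varphi}}(\HH)-(q-1)\E(W).
\]
The first term is $O(t^2)$ by Lemma \ref{graph}(a). By Lemma \ref{weak}(c), $\E(W)\ge c\,a_W(0,R)\ge ct$ for a large fixed $R$. Hence $q=1$, and Corollary \ref{weakreg} applies. Finally, an integer chain of finite mass is integer rectifiable \cite[4.2.16]{F}, so it has such a blow-up almost everywhere.
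\end{proof}

\section{Partial regularity theorem}
From now on $s_*=1/2$, so that $\gamma$ depends only on $d$. Let $\Sigma_r$ be the set of points of $\spt T$ that are not regular at scale $r$.

\begin{theorem}\label{main}
For every $m\ge1$ there is $s_0=s_0(d,m)<1$ with the following property. Let $s\in[s_0,1)$ and $1\le k\le d-2$, and let the $k$-current $T$ be minimizing in $\Omega$. Then:
\begin{itemize}
\item[(i)] the singular set of $T$ is relatively closed in $\Omega$ and has Hausdorff dimension at most $k-m(1-s)$;
\item[(ii)] the regular set is an embedded oriented $C^{1,\gamma}$ submanifold, with finite $\mathcal H^k$ measure in every compact subset of $\Omega$;
\item[(iii)] in $\Omega$, the current $T$ is integration over the regular set with multiplicity one.
\end{itemize}
\end{theorem}

The energy is spread over about $1/\s$ dyadic scales. The idea is that, after descending through that many scales, almost all of the remaining energy lies in regular balls. Given $\rho$, let $\nu^\rho$ be the restriction of $\nu_T$ to $\bigcup_{z\in\Sigma_\rho}\hB_{3\rho}(z)$, and put $\Theta^\rho(z,t)=t^{-\kappa}\nu^\rho(\hB_t(z))$.

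\begin{lemma}\label{bad}
Let $\eta>0$, let $\s$ be small in terms of $d$ and $\eta$, and put $\rho=e^{-1/\s}$. If $T$ is tame in $B_3$, then $\nu^\rho(\hB_1)\le\eta\,\nu_T(\hB_3)$.
\end{lemma}

\begin{proof}
Let $M=8L$. By Corollary \ref{density}(a) and Young's inequality, for each $\eta'>0$ there is $\Lambda(\eta')$ such that
\begin{equation}\label{high}
\Theta_T(z,t)\le\eta'\,(\Theta_T+a_T^2)(z,Mt)\qquad\text{whenever }\Theta_T(z,Mt)>\Lambda(\eta').
\end{equation}
By Fubini's theorem, for $t\ge3\rho$,
\begin{equation}\label{fubini}
\nu^\rho(\hB_R)\le Ct^{\s-n}\int_{B_{R+t}}\Theta^\rho(z,t)\,dz .
\end{equation}
Let $\langle\cdot\rangle$ denote the average over $t\in(e^{-1/(3\s)},e^{-1/(4\s)})$ with respect to $dt/t$. This interval has measure $1/(12\s)$. So Lemma \ref{weak}(b) and Fubini's theorem give
\begin{equation}\label{average}
\Big\langle t^{\s-n}\int_{B_2}(\Theta_T+a_T^2)(z,Mt)\,dz\Big\rangle\le C\nu_T(\hB_3).
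\end{equation}

Step 1: {\it A regularity criterion.} Put
\[
\mathbf X_\pi(z,t)=t^{-\kappa}X_{T,\pi}(\hB_t(z))+\s^{-1}t^{-\kappa}X_{T,\pi}\big(B_t(z)\times(t/2,t)\big).
\]
We claim that for each $\Lambda$ there is $\e(\Lambda)>0$ with the following property. If $T$ is tame in $B_M$, $\Theta_T(0,M)\le\Lambda$ and $\mathbf X_\pi(0,M)\le\e(\Lambda)$, then $\Sigma_{\e(\Lambda)}\cap B_2=\emptyset$.

Otherwise take counterexamples $T_j$ with $\e=1/j$, and points $z_j\in\Sigma_{1/j}\cap B_2$ converging to $z$. By Lemma \ref{zero}, $T_j\to\sum q_i\pi_i$. Every small parallelepiped has the form $D_{tA}$, with $t\in(M/2,M)$ and $A$ in the set where $dA$ has positive density. The second term of $\mathbf X_\pi$ and Fatou's lemma therefore give $\ell^2=\varsigma_\pi\ell$ in the limit, for almost all small parallelepipeds. So all $q_i$ equal $1$.

By Corollary \ref{density}(c), the limit is a single plane $\pi_1\ni z$ in some ball $B_{2r}(z)$ with $r\le1$. Tameness gives $\limsup_j\EE(z_j,\theta,\pi_1)\le C(\theta/r)^\alpha$ for $\theta<r$. For small $\theta$, Theorem \ref{epsreg} contradicts $z_j\in\Sigma_{1/j}$.

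Step 2: {\it Bounded density.} Let $T_j$ be as in Proposition \ref{limit}, and let $\rho_j\le e^{-1/(2\s)}$. We claim that $\nu^{\rho_j}(\hB_{1/4})\to0$.

Take $\phi_i$ and $\pi_i$ from Proposition \ref{limit}(a), with $\phi=1$ on $B_{1/3}$, and put $\mathbf X=\min_i\mathbf X_{\pi_i}$. The average over scales absorbs the factor $\s^{-1}$, and Fubini's theorem gives
\[
\limsup_j\Big\langle t^{\s-n}\int_{B_{1/3}}\mathbf X(z,Mt)\,dz\Big\rangle\le C\delta .
\]
In the range of the average, $\rho_j/t\to0$ uniformly. If $\Theta^{\rho_j}(z,t)>0$, then $B_{2t}(z)$ meets $\Sigma_{\rho_j}$. By Step 1, either \eqref{high} applies or $\mathbf X(z,Mt)>\e(\Lambda(\eta'))$. Thus
\[
\Theta^{\rho_j}(z,t)\le\eta'\,(\Theta_{T_j}+a_{T_j}^2)(z,Mt)+C(\eta')\,\mathbf X(z,Mt).
\]
By \eqref{fubini} and \eqref{average}, $\limsup_j\nu^{\rho_j}(\hB_{1/4})\le C\eta'\sup_j\nu_{T_j}(\hB_3)+C(\eta')\delta$. We let $\delta\to0$ and then $\eta'\to0$.

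Step 3: {\it Arbitrary density.} Now let $\rho=e^{-1/\s}$. Suppose that $\Theta_T(z,Mt)\le\Lambda(\eta')$ and $\Theta^\rho(z,t)>0$. Corollary \ref{density}(b) gives $\Theta_T(z,Mt)\ge c$. Since $\rho/(4t)\le e^{-1/(2\s)}$, Step 2 applies to the currents $T_{z,4t}$. It shows that $\Theta^\rho(z,t)\le c\eta'$ once $\s$ is small in terms of $\eta'$. Together with \eqref{high}, we get
\[
\Theta^\rho(z,t)\le\eta'\,(\Theta_T+a_T^2)(z,Mt)\qquad\text{for all }z\in B_2 .
\]
The lemma follows from \eqref{fubini} and \eqref{average}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The regular set is relatively open in $\spt T$ by definition. Let $E\subset\Omega$ be compact. After a dilation, $T$ is tame in $E+B_5$. For $r\le1$ put
\[
\mathcal N(r)=\nu_T\Big(\bigcup_{z\in\Sigma_r\cap E}\hB_{3r}(z)\Big).
\]
This function is finite and nondecreasing. Let $\rho=e^{-1/\s}$, and apply Lemma \ref{bad} at scale $r$ around the points of a maximal $r/2$-separated subset of $\Sigma_{\rho r}\cap E$. By bounded overlap, $\mathcal N(\rho r)\le C\eta\,\mathcal N(r)$. We choose $\eta$ with $C\eta\le e^{-m-1}=\rho^{(m+1)\s}$, which determines $s_0$. Iteration gives
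\[
\mathcal N(r)\le e^{m+1}r^{(m+1)\s}\mathcal N(1).
\]
By Corollary \ref{density}(b), $\Sigma_r\cap E$ is covered by at most $Cr^{-\kappa}\mathcal N(r)=O(r^{m\s-k})$ balls of radius $r$. This proves (i).

Next, cover $E\cap\Sigma_{\rho^i}\setminus\Sigma_{\rho^{i+1}}$ by balls of radius $t=\rho^{i+1}$, centered in this set and with bounded overlap. In each of them $\spt T$ is a graph. Its measure there is at most $Ct^k=Ce^{i+1}t^\kappa$, and hence at most $Ce^{i+1}\nu_T(\hB_t)$. Therefore
\begin{equation}\label{massbad}
\mathcal H^k(E\cap\Sigma_\rho)\le C\sum_{i\ge1}e^{i}\mathcal N(\rho^i)\le C\eta\,\mathcal N(1).
\end{equation}
The set $E\cap\spt T\setminus\Sigma_\rho$ is covered by finitely many graphs, so (ii) holds. The difference between $T$ and integration over the regular set is locally a flat $k$-chain supported in an $\mathcal H^k$-null set. It vanishes by \cite[4.1.20]{F}, which proves (iii).
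\end{proof}

\begin{corollary}\label{massconv}
In Proposition \ref{limit}, $|T_j|\to|T|$ as measures in $B_{1/2}$. Consequently, let $s_j\to1$ and let $T_j$ be minimizing in $\Omega$, with $(1-s_j)M_{s_j}(T_j)$ bounded. Then a subsequence converges in $\Omega$, together with its mass measures, to a locally mass minimizing integer rectifiable current.
\end{corollary}

\begin{proof}
Let $\rho=e^{-1/\s}$. By \eqref{massbad} and Lemma \ref{bad}, $|T_j|(\Sigma_\rho\cap B_1)\to0$. Let $z\in\spt T_j\cap B_1\setminus\Sigma_\rho$ have tangent plane $\pi'$, and let $\psi$ be a cutoff between $B_{\rho^2}(z)$ and $B_{2\rho^2}(z)$. Use \eqref{calib} with $\e=\rho^3$, and $X_{T_j,\pi'}\ge0$. For every $\pi$ we obtain
\[
\int_{\{r<\rho^3\}}\psi\,dX_{T_j,\pi}\ge T_j(\omega_{\pi'}-\omega_\pi)=e^{-3}\int\psi\,(1-\vec T_j\cdot\vec\pi)\,d|T_j|+o(\rho^{2k}).
\]
We sum over a covering with bounded overlap, which has $O(\rho^{-2k})$ elements by Corollary \ref{density}(b). Proposition \ref{limit}(a) then gives
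\[
\int\phi\,d|T_j|\le\sum_iT_j(\phi_i\vec\pi_i)+C\delta+o(1)\le\int\phi\,d|T|+C\delta+o(1).
\]
With lower semicontinuity, this proves the first claim. The second follows after a dilation from Lemmas \ref{local} and \ref{universal}, \eqref{dual} and Proposition \ref{limit}(b).
\end{proof}

\section{Full regularity for $1$-currents}
For curves, singular points can be removed altogether. The reason is that $|z|^{-s}$ is superharmonic when $d\ge3$. Two nearly parallel curves that meet can therefore lower their energy, on average, by a small random translation of one of them.

\begin{theorem}\label{curves}
Let $k=1$ and $d\ge3$. For every $\Lambda$ there is $s_1=s_1(d,\Lambda)<1$ with the following property. If $s\in[s_1,1)$, $T$ is minimizing in $B_2$ and $(1-s)M_s(T)\le\Lambda$, then $T$ has no singular points in $B_1$. It is thus given there by pairwise disjoint embedded $C^{1,\gamma}$ curves of multiplicity one.
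\end{theorem}

\begin{proof}
Take counterexamples $T_j$ with $s_j\to1$ and singular points $z_j\in B_1$.

Step 1: {\it Linear growth and alignment.} By Corollary \ref{massconv}, $T_j$ and $|T_j|$ converge to a locally length minimizing current $T$ and to $|T|$. By the classical monotonicity formula, there is an integer $Q$ with $|T|(\overline{B_r(z)})\le2Qr$ for $z\in\overline{B_{5/4}}$ and $r\le\frac18$. We claim that, for the same $z$ and $r$ and for large $j$,
\begin{equation}\label{ahlfors}
|T_j|(\overline{B_r(z)})<(2Q+1)r .
\end{equation}

Suppose that $r_j\to0$ and that \eqref{ahlfors} holds at points $p_j$ for $r_j<r\le\frac18$. By Corollary \ref{density}(a), the currents $(T_j)_{p_j,r_j}$ have locally bounded energy. By \eqref{ahlfors} and \eqref{dual}, they satisfy the hypothesis of Proposition \ref{limit}(b) at every fixed scale. So they subconverge, with their mass measures, to a length minimizer in $\R^d$ with mass at most $(2Q+1)R$ in $B_R$ for $R>1$. Such a current is a sum of at most $Q$ lines, not necessarily distinct. The lines are parallel and equally oriented, since otherwise two of them could be reconnected and shortened.

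If \eqref{ahlfors} failed at points $p_j$, the largest radii $r_j$ of failure would tend to zero. The limit just described would then have mass at least $2Q+1$ in $\overline{B_1}$, which is impossible. This proves \eqref{ahlfors}. The same blow-up argument now shows that, for any $\rho_j\to0$,
\begin{equation}\label{align}
\sup_{z\in B_{5/4},\ r\le10\rho_j}\ \min_{|e|=1}\ \frac1r\int_{B_r(z)}|\vec T_j-e|\,d|T_j|\longrightarrow0 .
\end{equation}

Step 2: {\it Two arcs meet at $z_j$.} The singular set is $\mathcal H^1$-null by Theorem \ref{main}. So we can choose $\rho_j\to0$ such that the boundary of $B=B_{\rho_j}(z_j)$ meets $\spt T_j$ only at regular points, and transversally. By \cite[4.2.25]{F}, $T_j\llcorner B$ is a sum, without cancellation, of simple loops and finitely many simple arcs ending on $\partial B$.

Apply \eqref{align} at the scale of the diameter of a subarc or loop. For large $j$, its length is at most $3/2$ times the distance between its endpoints. In particular there are no loops. If only one arc passed through $z_j$, we would have $|T_j|(B_r(z_j))\le3r$ for all small $r$. Suitable blow-ups at $z_j$ would then converge to a single line, by Step 1 and Corollary \ref{density}(c). This contradicts Corollary \ref{weakreg}. Hence at least two arcs pass through $z_j$. Let $P$ be one of them, and put $P'=T_j\llcorner B-P$.

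Step 3: {\it Averaging over translations.} Fix a large $j$; constants $C_j$ may depend on it. Near $\partial B$ the supports of $P$ and $P'$ are disjoint. We can thus choose $\zeta\in C_c^\infty(B;[0,1])$ and a small $h_1>0$ such that $\zeta=1$ on $B_{10h_1}(z)$ whenever $z\in\spt P$ lies within distance $10h_1$ of $\spt P'$.

For $|v|\le h_1$, move $T_j-P'$ by the diffeomorphism $\mathrm{id}+\zeta v$ and keep $P'$ fixed. This is a competitor. Its fractional mass is a smooth function of $v$ plus
\[
2\int_{\{|z-z'|<4h_1\}}K(z+v-z')\,\Upsilon\,d\mu,\qquad\mu=|P|\otimes|P'|,\quad\Upsilon=\vec T_j(z)\cdot\vec T_j(z').
\]
Let $J_h(z)=K(z)-\fint_{|v|=h}K(z+v)$. By superharmonicity and Taylor's formula,
\[
c\,|z|^{-s}1_{\{|z|<h/4\}}\le J_h(z)\le C|z|^{-s}\min\{1,h^2/|z|^2\}.
\]
Averaging the minimality inequality over $|v|=h$ removes the linear term of the smooth function. It leaves
\[
\int_{\{|z-z'|<h_1/8\}}J_h(z-z')\,\Upsilon\,d\mu\le C_jh^2 .
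\]
We integrate against $h^{s-3}dh$ over $(h_0,h_1)$, where $h_0<h_1/2$. The right side stays bounded as $h_0\to0$. The resulting kernel is comparable, with constants independent of $j$, to $\psi(|z-z'|)$, where $\psi(t)=t^{-s}(t+h_0)^{s-2}$.

Let $f(t)=\mu(\{|z-z'|<t\})$, and let $b(t)$ be the measure of the subset where $\Upsilon<\frac12$. Summing over $t=2^{-i}h_1/8$, $i\ge0$, we have obtained
\begin{equation}\label{marchal}
c\sum_t\psi(t)f(t)-C\sum_t\psi(t)b(t)\le C_j .
\end{equation}
Take a maximal $t$-separated set of points of $\spt P$ lying within distance $t$ of $\spt P'$. In the ball of radius $2t$ around each of them, the pairs with $\Upsilon<\frac12$ have measure $o(1)t^2$, by \eqref{ahlfors} and \eqref{align}. In the ball of radius $3t$, both $P$ and $P'$ have length at least $t$. Hence $b(t)\le o(1)f(8t)$, uniformly in $t$, as $j\to\infty$.

For large $j$ the second sum in \eqref{marchal} can therefore be absorbed, and $\sum_t\psi(t)f(t)\le C_j$. But $f(t)\ge ct^2$, because $P$ and $P'$ meet at $z_j$. So the sum diverges as $h_0\to0$, a contradiction.
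\end{proof}

\section*{Conclusions}
Minimizers of the fractional mass have an interior regularity theory in every codimension, and in one respect it is simpler than the classical one: there are no flat singular points. Several questions remain open.

For $s$ away from $1$ we have not proved that minimizers have locally finite mass. By Theorem \ref{flat}, this is all that is missing for regularity $|T|$-almost everywhere. We do not expect the dimension bound in Theorem \ref{main} to be sharp, and we do not know whether the threshold in Theorem \ref{curves} can be taken independent of $\Lambda$. We have not addressed smoothness beyond $C^{1,\gamma}$ or the behavior at the boundary. Finally, it would be interesting to know whether a similar excess exists for the functional studied in \cite{Se,CFP1,CFP2}.

\end{document}
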